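\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\def\PP{{\mathbf P}}
\def\Aff{{\mathbf A}}
\def\rk{\operatorname{rank}}

\begin{document}

\title{Degrees of linear sections of determinantal and Grassmann varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the degree of an arbitrary linear section of a determinantal or
Grassmann variety in terms of the dimension $K$ of the linear space. Up to
scalars, a $K$-dimensional space of matrices over an algebraically closed field
contains either infinitely many or at most $e^{2\pi\sqrt K}$ matrices of rank
one. The exponent is optimal up to a constant factor, whereas B\'ezout's theorem
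gives $2^{K-1}$. We obtain the optimal order also for each fixed rank, and for
$G(l,m)$ with $l$ fixed. Over all Grassmann varieties together the maximal degree
is $\exp(K^{1/2+o(1)})$. We apply this to product vectors in tensor spaces.
Moreover we show that over $F_q$ a matrix of rank one can be found in worst case
time $q^{O(\sqrt K)}$, up to a polynomial factor. This is optimal under the
randomized exponential time hypothesis.
\end{abstract}
\maketitle

\section{Introduction}
\label{intro}

Let $F$ be an algebraically closed field of any characteristic. Let
$D_r=D_r(a,b)$ be the projective variety of $a\times b$ matrices of rank at most
$r$, and let $G(l,m)$ be the Grassmann variety in its Pl\"ucker embedding. By the
degree of a closed set we mean the sum of the degrees of all its irreducible
components. For a finite set this is the number of points.

We are concerned with the following problem: ``How large can the degree of the
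intersection of one of these varieties with $\PP(W)$ be, if all we know about the
linear space $W$ is its dimension $K$?'' In the first case, that of the Segre
variety $D_1$, this includes the question of how many matrices of rank one a
$K$-dimensional space can contain, when there are only finitely many up to
scalars. Finding and counting these matrices is a basic step in tensor
decomposition, and in quantum information theory, where they are called product
vectors. See \cite{JLV} for an account.

The results known to us are of three kinds. For general spaces, and for spaces
spanned by general product vectors, the intersection is well understood, see
\cite{WS} and \cite{JLV}. For arbitrary spaces there are sharp bounds in terms of
the size of the matrices. Thus a finite section of $D_1(a,b)$ has at most
$\binom{a+b-2}{a-1}$ points, see \cite{Na}, and the worst case degree of a
Nullstellensatz certificate for an empty section of $D_r(a,b)$ is determined in
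\cite{DJL}. Finally, in terms of $K$ alone, B\'ezout's theorem gives the bound
$2^{K-1}$ for $D_1$ and $G(l,m)$, and $(r+1)^{K-1}$ for $D_r$. For arbitrary
intersections of quadrics the bound $2^{K-1}$ is attained. General sections of
Segre varieties, on the other hand, have at most about $4^{\sqrt K}$ points. We
know of no earlier subexponential upper bound.

For symmetric matrices of rank one the problem is part of the conjectures of
Eisenbud, Green and Harris \cite{EGH} on finite schemes cut out by quadrics. There
$K$ is the value of a Hilbert function in degree $2$. For matrices $(x_iy_j)$ the
number $K$ does not control the products $x_ix_j$ and $y_iy_j$ in this way, and we
make no use of these conjectures.

We show that the square root is the right order. By Theorem \ref{det}, a section
of $D_1$ has at most $e^{2\pi\sqrt K}$ isolated points, and a section of $D_r$ has
degree at most
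\[(K+1)^{r^2}e^{2\pi r\sqrt K}.\]
It follows that the logarithm of the maximal degree has order $r\sqrt K$,
uniformly for $r\le\sqrt K/\log(K+1)$. By Theorem \ref{grass}, a section of
$G(l,m)$ has degree at most
\[\exp\Bigl(203\sqrt{K(1+\log\min\{l,K\})}\Bigr).\]
For each fixed $l\ge2$ the exponent again has the optimal order. If $l$ is allowed
to vary, the maximal degree is $\exp(K^{1/2+o(1)})$, but a factor $\sqrt{\log K}$
remains between the exponents in our upper and lower bounds. No assumption of
transversality or reducedness is made.

Hansen, Johnsen and Ranestad \cite{HJR} used Borel's fixed point theorem to show
that the maximal dimension of a linear section of $G(l,m)$ is attained at a Borel
stable subspace. The degree is not semicontinuous, so we cannot degenerate $W$
itself. We degenerate its image in the normal space at each point of the section.
This selects a small system of equations which gives the correct tangent space at
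that point, and whose weighted B\'ezout number is small. A non-reduced point needs
$t$ further quadrics. They cost a factor $2^t$, but they also give the point
multiplicity at least $2^t$, and the two factors cancel.

In Section \ref{basic} we prove the general facts about degrees and degenerations
that are needed for this.

In Section \ref{matrices} we treat the determinantal varieties, where a single
system of equations serves for all the points.

In Section \ref{grassmann} we treat $G(l,m)$. Here the system depends on the
point, but only through a partition of an integer not exceeding $3K$.

In Section \ref{appl} we pass to tensors with any number of factors and to flag
varieties. We also give the algorithm over finite fields.

In Section \ref{questions} we list what has been answered and what remains open.

\section{Basic Facts about Degrees and Degenerations}
\label{basic}

The degree of an affine variety is that of its projective closure. We use
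B\'ezout's inequality $\deg(Z\cap Z')\le\deg Z\cdot\deg Z'$, see
\cite[Example 12.3.1]{Fu1}. All logarithms are natural, and $K\ge1$.

\begin{defn}
For a projective variety $X\subset\PP(V)$, let $\delta_K(X)$ be the maximal degree
of $X\cap\PP(W)$, taken over all subspaces $W\subset V$ of dimension at most $K$.
Let $\nu_K(X)$ be the maximal number of isolated points of such an intersection.
\end{defn}

\begin{lemma}\label{slice}
We have $\nu_K(X)\le\delta_K(X)\le K\nu_K(X)$.
\end{lemma}
\begin{proof}
The first inequality is clear. For $0\le e\le K-1$, let $Z_e$ be the union of the
$e$-dimensional components of $X\cap\PP(W)$. A general subspace of codimension $e$
in $\PP(W)$ meets $Z_e$ in $\deg Z_e$ distinct points. None of them lies on a
component of another dimension, since such a component meets $Z_e$ in dimension
less than $e$. So they are isolated points of a smaller linear section, and
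$\deg Z_e\le\nu_K(X)$.
\end{proof}

Borel's fixed point theorem \cite[Theorem 10.4]{Bo} says that a connected solvable
linear algebraic group acting on a non-empty projective variety has a fixed point.
We use it in the following form.

\begin{lemma}\label{borel}
Let a connected solvable linear algebraic group $B$ act linearly on $N$, and let
$U\subset N$ be a subspace. There is a $B$-stable subspace $U_0$, with
$\dim U_0=\dim U$, that has the following property. For every subspace $M$ with
$U_0\cap M=0$ there is an $h\in B$ with $hU\cap M=0$.
\end{lemma}
\begin{proof}
Take a fixed point $U_0$ in the closure of the orbit of $U$ in the Grassmann
variety. The subspaces that meet $M$ trivially form an open set. If this set
contains $U_0$, then it meets the orbit.
\end{proof}

Next we recall the weighted form of B\'ezout's bound. If the variables $x_v$ have
weights $c_v$, then the weight of the monomial $x^\alpha$ is $\sum c_v\alpha_v$.

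\begin{lemma}\label{weights}
Let $Y\subset\Aff^{n+e}$ be the graph of polynomials $f_1,\dots,f_e$ in
$x_1,\dots,x_n$. Give $x_v$ a weight $c_v\in(0,1]$, and suppose that all monomials
of all the $f_i$ have weight at most $1$. Then $\deg Y\le\prod_v c_v^{-1}$.
\end{lemma}
\begin{proof}
The polynomials of degree at most $D$ on $\Aff^{n+e}$ restrict to a space of
functions on $Y$ whose dimension is asymptotic to $\deg Y\cdot D^n/n!$. This space
lies in the span of the monomials $x^\alpha$ of weight at most $D$. Their number
is asymptotic to the volume $D^n/(n!\prod c_v)$ of the corresponding simplex.
\end{proof}

The products that arise will be estimated by Euler's formula. For $u>0$ it gives
\begin{equation}\label{euler}
\prod_{j\ge1}\Bigl(1+\frac u{j^2}\Bigr)=\frac{\sinh\pi\sqrt u}{\pi\sqrt u}
\le e^{\pi\sqrt u}\min\Bigl\{1,\frac1{2\pi\sqrt u}\Bigr\}.
\end{equation}

\begin{defn}
Let $X\subset Y\subset\Aff^n$ be smooth irreducible closed subvarieties, and let
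$L\subset\Aff^n$ be an affine subspace with direction space $\vec L$. A point
$p\in X\cap L$ is \emph{tight} for $Y$ if
\[T_pY\cap\vec L=T_pX\cap\vec L.\]
\end{defn}

A tight point that is isolated in $X\cap L$ need not be isolated in $Y\cap L$.
Nevertheless the number of such points is controlled by $Y$.

\begin{prop}\label{tight}
Suppose that $X$ is the zero set of polynomials of degree at most $2$, and fix
$t\ge0$. Let $\Gamma$ be the set of isolated points $p$ of $X\cap L$ that are
tight for $Y$ and have $\dim(T_pX\cap\vec L)=t$. Then $|\Gamma|\le\deg Y$.
\end{prop}
\begin{proof}
We may assume that the finite set $\Gamma$ is non-empty. For $p\in\Gamma$ put
$T_p=T_pY\cap\vec L$. The linear forms that vanish on $\vec L$ restrict to a space
of forms on $T_pY$ of dimension $\dim Y-t$, with common kernel $T_p$. Let
$L'\supset L$ be cut out by $\dim Y-t$ general affine linear equations of $L$.
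Then $Y\cap L'$ is smooth of dimension $t$ at every $p\in\Gamma$, with tangent
space $T_p$. Let $Z$ be the union of the components of $Y\cap L'$ that meet
$\Gamma$. It has pure dimension $t$, and $\deg Z\le\deg Y$. If $t=0$ we are done.

Let $\mathcal Q$ be the space spanned by the polynomials of degree at most $2$
that vanish on $X$, and by the affine linear equations of $L$. Its zero set is
$X\cap L$, which contains no irreducible subvariety of positive dimension through
a point of $\Gamma$. Hence, for general $q_1,\dots,q_t\in\mathcal Q$ and each $i$,
all components of $Z\cap\{q_1=\dots=q_i=0\}$ that meet $\Gamma$ have dimension
$t-i$. Intersect the cycle $Z$ with the $q_i$ one at a time, and keep only these
components at each step, with their multiplicities. The degree at most doubles at
each step. Since $Z$ is smooth at the points of $\Gamma$, the $q_i$ form a regular
sequence there, and we obtain
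\[\sum_{p\in\Gamma}\operatorname{length}\mathcal O_{Z,p}/(q_1,\dots,q_t)
\le2^t\deg Z.\]

By tightness $T_pZ=T_pX\cap\vec L$, and the differential of every member of
$\mathcal Q$ vanishes on this space. So all the $q_i$ lie in $\mathfrak m^2$, where
$\mathfrak m$ is the maximal ideal of the regular local ring $\mathcal O_{Z,p}$.
The length above is the multiplicity of the ideal $(q_1,\dots,q_t)$. It is at least
the multiplicity $2^t$ of $\mathfrak m^2$. Therefore $2^t|\Gamma|\le2^t\deg Y$.
\end{proof}

\section{Linear Sections of Determinantal Varieties}
\label{matrices}

We start with the sections that give the lower bound.

\begin{exa}\label{detlower}
Let $K\ge2$ and $s=\lfloor\sqrt{K-1}\rfloor$, so that $2s\ge s+1\ge\sqrt K$. The
variety $D_r(r+s,r+s)$ has codimension $s^2$ and degree
\[\prod_{i,j=1}^s\Bigl(1+\frac r{i+j-1}\Bigr),\]
see \cite[Example 14.4.14]{Fu1}. For a general space $W$ of dimension
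$s^2+1\le K$, the section consists of that many points. For $r=1$ the number is
$\binom{2s}s=4^{\sqrt K-O(\log K)}$. For $r\le\sqrt K$ it is at least
$(1+r/(2s))^{s^2}\ge2^{rs/2}\ge2^{r\sqrt K/4}$.
\end{exa}

\begin{thm}\label{det}
For all $a,b,K,r\ge1$ we have
\[\nu_K(D_r(a,b))\le(K+1)^{r^2-1}e^{2\pi r\sqrt K},\qquad
\delta_K(D_r(a,b))\le(K+1)^{r^2}e^{2\pi r\sqrt K}.\]
\end{thm}
\begin{proof}
Let $\dim W\le K$, and let $\Gamma$ be the set of isolated points of
$D_r\cap\PP(W)$ that have rank exactly $r$. We shall prove that
\begin{equation}\label{exact}
|\Gamma|\le2^{-r}(K+1)^{r^2-1}e^{2\pi r\sqrt K}.
\end{equation}
An isolated point of rank $\rho<r$ is also isolated in $D_\rho\cap\PP(W)$. So the
first bound of the theorem follows by summing over the ranks, and the second then
follows from Lemma \ref{slice}. We may assume that $\Gamma$ is non-empty.

\emph{Step 1: reduction to $a=r+K$.} Let $w\in W$ be non-zero, and put
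$k=\min\{\rk w,r+1\}$. Fix a $k$-dimensional subspace of the column space of $w$.
A linear map $\phi:F^a\to F^{r+K}$ with $\rk\phi w<k$ fails to be injective on this
subspace. That is a condition of codimension $r+K-k+1\ge K>\dim\PP(W)$. Hence a
general $\phi$ satisfies
\[\min\{\rk\phi w,r+1\}=\min\{\rk w,r+1\}\qquad\text{for all }w\in W.\]
In particular $w\mapsto\phi w$ is injective on $W$, and we may replace $W$ by
$\phi W$.

\emph{Step 2: the varieties $X$ and $Y$.} Write matrices in block form
\[w=\begin{pmatrix}P&Q\\R&S\end{pmatrix},\]
where $P$ has size $r\times r$ and $S$ has size $K\times(b-r)$. The rows and
columns of each block are numbered from $1$. Consider the affine space of pairs
$(w,\xi)$, where $P_{11}=1$ and $\xi$ is a $K\times r$ matrix. In it put
\begin{align*}
X&=\{R=\xi P,\ S=\xi Q\},\\
Y&=\{R=\xi P,\ S_{ij}=(\xi Q)_{ij}\text{ whenever }ij\le K\}.
\end{align*}
Both are graphs of polynomial maps, so they are smooth and irreducible, and $X$ is
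defined by quadrics. Give the free variables on $Y$ the weights
\[c(\xi_{ik})=\frac{i^2}{i^2+K},\qquad c(Q_{kj})=\frac{j^2}{j^2+K},\qquad
c(P_{kk'})=\frac1{K+1},\]
and give the $S_{ij}$ with $ij>K$ the weight $1$. The inequality
$c(\xi_{ik})+c(Q_{kj})\le1$ is equivalent to $ij\le K$. Since $i\le K$, we also
have $c(\xi_{ik})+c(P_{kk'})\le1$. Lemma \ref{weights} and \eqref{euler} give
\begin{equation}\label{degY}
\deg Y\le(K+1)^{r^2-1}\Bigl(\frac{e^{\pi\sqrt K}}{2\pi\sqrt K}\Bigr)^{2r}
\le\frac{(K+1)^{r^2-1}e^{2\pi r\sqrt K}}{2^rK}.
\end{equation}

\emph{Step 3: tightness is an open condition.} The group $GL_a\times GL_b$ acts on
matrices. For an element $g$ of it, let $L_g$ be the set of pairs $(w,\xi)$ in our
affine space with $w\in gW$. Fix $p=[w]\in\Gamma$, and let $\Omega_p$ be the open
set of those $g$ for which $gw$ has $\det P\ne0$ and $P_{11}\ne0$.

Forgetting $\xi=RP^{-1}$ identifies $X\cap\{\det P\ne0\}$ with the variety of
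matrices of rank $r$ that have $\det P\ne0$ and $P_{11}=1$. So for $g\in\Omega_p$
the point $gp$ gives an isolated point $p_g$ of $X\cap L_g$. Moreover
\[\dim(T_{p_g}X\cap\vec L_g)=\dim(\widehat T_w\cap W)-1,\]
where $\widehat T_w$ is the tangent space at $w$ to the variety of matrices of rank
$r$. This number lies between $0$ and $K-1$, and it does not depend on $g$. The
dimension of the larger space $T_{p_g}Y\cap\vec L_g$ is upper semicontinuous on
$\Omega_p$. Hence the set $\Omega'_p$ of those $g\in\Omega_p$ for which $p_g$ is
tight is open.

\emph{Step 4: the set $\Omega'_p$ is non-empty.} Choose $g_0$ such that $g_0w$ has
$P=I$ and $Q=R=S=0$. Let $U$ be the space of the blocks $S$ of all matrices in
$g_0W$. Let $B$ be the group that multiplies the last $K$ rows from the left by an
invertible upper triangular matrix, and the last $b-r$ columns from the right by an
invertible lower triangular matrix. It fixes $g_0w$, and it acts on the space of
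blocks $S$.

Take $U_0$ as in Lemma \ref{borel}. The diagonal matrices act on the matrix units
$E_{ij}$ by distinct characters, so $U_0$ is spanned by matrix units. Together with
$E_{ij}$ it contains all $E_{i'j'}$ with $i'\le i$ and $j'\le j$. Thus
$E_{ij}\in U_0$ implies $ij\le\dim U_0\le K$. Let $M$ be the span of the $E_{ij}$
with $ij>K$. Then $U_0\cap M=0$, and so $hU\cap M=0$ for some $h\in B$.

Put $g=hg_0$. At $p_g$ we have $P=I$, $Q=0$ and $\xi=0$. If we denote the
components of a tangent vector by dots, then
\[T_{p_g}X=\{\dot R=\dot\xi,\ \dot S=0\},\qquad
T_{p_g}Y=\{\dot R=\dot\xi,\ \dot S\in M\}.\]
A vector in $\vec L_g$ has $\dot S\in hU$. Hence $p_g$ is tight.

\emph{Step 5: conclusion.} The group is irreducible and $\Gamma$ is finite, so some
$g$ lies in all the $\Omega'_p$. Apply Proposition \ref{tight} to $L_g$, for
$t=0,\dots,K-1$. We obtain $|\Gamma|\le K\deg Y$, and \eqref{degY} gives
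\eqref{exact}.
\end{proof}

Together with Example \ref{detlower} this gives:

\begin{cor}\label{detorder}
If a space of matrices of dimension $K$ contains only finitely many matrices of
rank one up to scalars, then it contains at most $e^{2\pi\sqrt K}$ of them. For
$K\ge2$ and $1\le r\le\sqrt K/\log(K+1)$ we have
\[\frac{\log2}4\,r\sqrt K\ \le\ \log\max_{a,b}\delta_K(D_r(a,b))\ \le\
(2\pi+1)\,r\sqrt K.\]
\end{cor}

\begin{rem}
For $r=1$ the variety $Y$ is, apart from free coordinates, an affine piece of a
ladder determinantal variety. The degrees of these varieties are known exactly, see
for example \cite{CN}. The observation that an order ideal with $K$ elements lies
below a hyperbola is also used in polynomial identity testing, see \cite{FGS}.
\end{rem}

\section{Linear Sections of $G(l,m)$}
\label{grassmann}

Again we start with the lower bound.

\begin{exa}\label{grasslower}
Let $K\ge2$ and $s=\lfloor\sqrt{2K}\rfloor$. The variety $G(2,s+2)$ has codimension
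$\binom s2\le K-1$ in its Pl\"ucker space, and its degree is
$\frac1{s+1}\binom{2s}s$, see \cite[Example 14.7.11]{Fu1}. It is a linear section
of $G(l,m)$ as soon as $l\ge2$ and $m\ge l+s$. For these $l$ and $m$ we get
\[\nu_K(G(l,m))\ge\frac1{s+1}\binom{2s}s=4^{\sqrt{2K}-O(\log K)}.\]
\end{exa}

\subsection{Borel stable subspaces of the normal space}

Let $V$ have the ordered basis $a_l,\dots,a_1,b_1,\dots,b_{m-l}$, and let
$B\subset GL(V)$ be the group of upper triangular matrices in this basis. It fixes
the point $o=[a_1\wedge\dots\wedge a_l]$ of $G(l,m)$.

By a \emph{minor of order $k$} we mean a pair $(R,C)$ of sets with $k$ elements
each, where $R\subset\{1,\dots,l\}$ is the set of rows and
$C\subset\{1,\dots,m-l\}$ is the set of columns. Let $e_{R,C}$ be the wedge product
of the $a_i$ with $i\notin R$ and the $b_j$ with $j\in C$. These vectors form a
basis of $\wedge^lV$, and we denote the coordinates by $p_{R,C}$. The coordinates of
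order $1$ form a matrix $x=(x_{ij})$. For a suitable choice of signs, the part $X$
of $G(l,m)$ in the affine space $p_{\emptyset,\emptyset}=1$ is the graph
\begin{equation}\label{chart}
p_{R,C}=\det x_{R,C},\qquad|R|\ge2.
\end{equation}
It is also the zero set of the Pl\"ucker quadrics, so Proposition \ref{tight}
applies to it.

The $e_{R,C}$ of order at most $1$ span the tangent space at $o$ to the cone over
$G(l,m)$. Let $N$ be the quotient of $\wedge^lV$ by this space. The following is
the description of Borel stable subspaces by order ideals, as in \cite{HJR},
written out for $N$.

\begin{lemma}\label{stable}
A $B$-stable subspace of $N$ is spanned by the $e_{R,C}$ for a set $I$ of minors of
order at least $2$. The set $I$ is closed under the following operations:
\begin{enumerate}
\item replacing a row, or a column, by a smaller one that is not yet present;
\item deleting one row and one column from a minor of order at least $3$.
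\end{enumerate}
\end{lemma}
\begin{proof}
The diagonal matrices act on the $e_{R,C}$ by distinct characters, which gives the
first statement. Consider the element of $B$ that adds an earlier basis vector $u$
to a basis vector $v$. If a wedge product of basis vectors contains $v$ but not $u$,
then this element adds to it the product in which $v$ is replaced by $u$. The
replacements $a_i\mapsto a_{i'}$ with $i'>i$ and $b_j\mapsto b_{j'}$ with $j'<j$
give (1). The replacements $b_j\mapsto a_i$ give (2).
\end{proof}

In the next definition and the two lemmas that follow it, $I$ is a set as in Lemma
\ref{stable} with $|I|\le K-1$. We write $\Pi(R)$ for the product of the elements of
$R$.

\begin{defn}
The \emph{type} of $I$ is the sequence $d=(d_1,\dots,d_l)$, where $d_i$ is the number
of minors of order $2$ or $3$ in $I$ that have $i$ as a row.
\end{defn}

\begin{lemma}\label{types}
\begin{enumerate}
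\item The type $d$ is a partition of an integer not exceeding $3K$, and $d_i=0$ for
$i>K$.
\item For given $K$ there are at most $e^{\pi\sqrt{2K}}$ possible types.
\item If $(R,C)\in I$ has order $2$ or $3$ and $i\in R$, then
$432\,i\,d_i\ge\Pi(R)\Pi(C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Replacing the row $i+1$ by $i$ maps the members of $I$ that have the row $i+1$
but not $i$ injectively to those that have the row $i$ but not $i+1$. So
$d_i\ge d_{i+1}$. Clearly $\sum d_i\le3|I|$. If $d_i>0$, then Lemma \ref{stable}
shows that $(\{1,i'\},\{1,2\})\in I$ for $2\le i'\le i$. Hence $i-1\le K-1$.

(2) For every $u>0$, the number of partitions of integers up to $3K$ is at most
\[e^{3Ku}\prod_{k\ge1}\frac1{1-e^{-ku}}
=\exp\Bigl(3Ku+\sum_{k\ge1}\frac1{k(e^{ku}-1)}\Bigr)
\le\exp\Bigl(3Ku+\frac{\pi^2}{6u}\Bigr).\]
Take $u=\pi/\sqrt{18K}$.

(3) Let $C=\{j_1<\dots<j_k\}$. Choose distinct positive integers $u_s\le j_s$ in the
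order $s=1,\dots,k$. There are at least $j_s-s+1\ge j_s/s$ choices for $u_s$. So we
obtain at least $\Pi(C)/(k!)^2$ different sets $C'=\{u_1,\dots,u_k\}$. The $s$-th
smallest element of $C'$ is at most $j_s$. Hence $C'$ arises from $C$ by operations
of the first kind in Lemma \ref{stable}, applied to $j_1,\dots,j_k$ in turn.

Do the same for $R=\{i_1<\dots<i_k\}$, but keep $u_h=i$ for the index $h$ with
$i_h=i$. For $s<h$ we have $u_s<i$ automatically, so there are still at least
$i_s/s$ choices for each $s\ne h$. This gives at least $\Pi(R)/(i\,k!\,(k-1)!)$ sets
$R'$ that contain $i$. All the pairs $(R',C')$ lie in $I$, and
$(k!)^3(k-1)!\le432$.
\end{proof}

\subsection{The equations attached to a type}

For a type $d$, give $x_{ij}$ the weight
\[c_{ij}=\Bigl(1+\frac{1296\,d_i}{i\,j^2}\Bigr)^{-1}.\]
Call a minor of order at least $2$ \emph{light} if all monomials of $\det x_{R,C}$
have weight at most $1$. Let $Y_d\supset X$ be the variety defined by the equations
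\eqref{chart} for the light minors only. It depends on $d$, but not otherwise on
$I$. Put $H=1+\log\min\{l,K\}$.

\begin{lemma}\label{light}
If $I$ has type $d$, then all members of $I$ are light, and
\[\deg Y_d\le\exp\bigl(36\pi\sqrt{3KH}\bigr).\]
\end{lemma}
\begin{proof}
Let $x_{i_1j_1}\cdots x_{i_kj_k}$ be a monomial in the determinant of a member of
$I$. Put $\sigma_v=i_vj_v$, and number the factors such that
$\sigma_1\ge\dots\ge\sigma_k$. Put $\rho=\sigma_1/\sigma_2\ge1$.

Let $J$ be a set of two or three of the factors. Their rows and columns form a member
of $I$, by Lemma \ref{stable}(2). In particular all the $d_{i_v}$ are positive, and
we can write
\[c_{i_vj_v}=\frac{z_v}{1+z_v},\qquad z_v=\frac{\sigma_v^2}{1296\,i_vd_{i_v}}.\]
By Lemma \ref{types}(3),
\[z_v\le\frac{\sigma_v^2}{3\prod_{u\in J}\sigma_u}\qquad\text{for }v\in J.\]
The set $J=\{1,2\}$ gives $z_1\le\rho/3$ and $z_2\le1/(3\rho)$.

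Suppose that $k\ge3$. For $v=2$ we use $J=\{1,2,3\}$. For $v\ge3$ we use
$J=\{1,2,v\}$ and the inequality $\sigma_v\sigma_3\le\sigma_2^2$. In both cases we
get $z_v\le1/(3\rho\sigma_3)$. The rows $i_3,\dots,i_k$ are distinct, so
$\sigma_3\ge k-2\ge(k-1)/2$.

Thus $\sum_{v\ge2}z_v\le2/(3\rho)$ for every $k\ge2$, and the weight of the monomial
is at most
\[\frac{z_1}{1+z_1}+\sum_{v\ge2}z_v\le\frac\rho{\rho+3}+\frac2{3\rho}\le1.\]
The last inequality is equivalent to $\rho\ge6/7$. This proves the first statement.

The variety $Y_d$ is a graph over the space of the $x_{ij}$ and of those $p_{R,C}$ of
order at least $2$ that are not light. Give the latter the weight $1$. Lemma
\ref{weights}, formula \eqref{euler} and the Cauchy--Schwarz inequality give
\[\log\deg Y_d\le36\pi\sum_i\sqrt{d_i/i}
\le36\pi\Bigl(\sum_id_i\Bigr)^{1/2}\Bigl(\sum_{i\le\min\{l,K\}}\frac1i\Bigr)^{1/2}.\]
The two last sums are at most $3K$ and $H$, respectively.
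\end{proof}

We can now prove the bound for $G(l,m)$.

\begin{thm}\label{grass}
For all $1\le l<m$ and all $K$ we have
\[\delta_K(G(l,m))\le\exp\Bigl(203\sqrt{K(1+\log\min\{l,K\})}\Bigr).\]
\end{thm}
\begin{proof}
Let $\dim W\le K$, and let $\Gamma$ be the set of isolated points of
$G(l,m)\cap\PP(W)$. For $g\in GL(V)$, let $L_g$ be the part of $gW$ where
$p_{\emptyset,\emptyset}=1$.

For $p\in\Gamma$ choose $g_p$ with $g_pp=o$, and let $U$ be the image of $g_pW$ in
$N$. It has dimension at most $K-1$. Choose $U_0$ as in Lemma \ref{borel}. Let $I$ be
its set of minors, and let $d=d(p)$ be the type of $I$. Let $M\subset N$ be spanned
by the $e_{R,C}$ that are not light for $d$. By Lemma \ref{light} we have
$U_0\cap M=0$. So $hU\cap M=0$ for some $h\in B$.

The determinants in \eqref{chart} have no linear terms. Therefore $T_oY_d$ consists
of the vectors with $p_{\emptyset,\emptyset}=0$ whose image in $N$ lies in $M$, while
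$T_oX$ consists of those whose image is zero. For $g=hg_p$ the image of $\vec L_g$
lies in $hU$. So $gp=o$ is a point of $X\cap L_g$ that is tight for $Y_d$.

We now argue as in Step 3 of the proof of Theorem \ref{det}. On the open set of those
$g$ for which $gp\in X$, the dimension of $T_{gp}X\cap\vec L_g$ is constant, and that
of $T_{gp}Y_d\cap\vec L_g$ is upper semicontinuous. Hence $gp$ is tight for
$Y_{d(p)}$ for all $g$ in a non-empty open subset of $GL(V)$. Choose $g$ in all these
finitely many subsets.

Apply Proposition \ref{tight} to $X\subset Y_d$ and $L_g$, for each type $d$ and each
$t=0,\dots,K-1$. By Lemmas \ref{types}(2) and \ref{light},
\[|\Gamma|\le K\exp\bigl(\pi\sqrt{2K}+36\pi\sqrt{3KH}\bigr).\]
Lemma \ref{slice} contributes one more factor $K$. Finally $K^2\le e^{2\sqrt K}$ and
$2+\pi\sqrt2+36\pi\sqrt3<203$.
\end{proof}

Together with Example \ref{grasslower} this gives:

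\begin{cor}\label{grassorder}
As $K\to\infty$ we have $\max_m\delta_K(G(l,m))=\exp(\Theta(\sqrt K))$ for each fixed
$l\ge2$, and $\max_{l,m}\delta_K(G(l,m))=\exp(K^{1/2+o(1)})$. The same holds for the
maximal number of points of a finite linear section.
\end{cor}

\section{Applications to Tensors and to Computation}
\label{appl}

\subsection{Product vectors and flag varieties}

Since Theorem \ref{grass} is uniform in $l$ and $m$, it applies to every variety that
is a linear section of some Grassmann variety.

\begin{cor}\label{tensors}
The Segre variety $\Sigma\subset\PP(V_1\otimes\dots\otimes V_n)$ satisfies
\[\delta_K(\Sigma)\le\exp\Bigl(203\sqrt{K(1+\log\min\{n,K\})}\Bigr).\]
The bound $\exp(203\sqrt{K(1+\log K)})$ holds for every product of varieties of
partial flags, embedded by a product of positive powers of the Pl\"ucker line
bundles.
\end{cor}
\begin{proof}
Put $V=\bigoplus V_i$ and $l=\sum l_i$. The points of
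$\PP(\bigotimes\wedge^{l_i}V_i)\subset\PP(\wedge^lV)$ are fixed by the torus that
scales the $V_i$ separately. If such a point belongs to $G(l,V)$, then the
corresponding subspace is a direct sum of subspaces of the $V_i$, necessarily of
dimensions $l_i$. So $\prod G(l_i,V_i)$ is a linear section of $G(l,V)$. The case
where all $l_i=1$ is the first statement.

An inclusion between two subspaces, and in particular an equality, is expressed by
bilinear equations in their Pl\"ucker coordinates, see \cite[Section 9.1]{Fu2}. After
multiplication by the coordinates of the other factors, these equations are linear on
the product. If we repeat each factor as often as the power of its line bundle
prescribes, we obtain the varieties of the second statement.
\end{proof}

Thus, if a $K$-dimensional space of tensors contains only finitely many product
vectors up to scalars, then it contains at most $\exp(K^{1/2+o(1)})$ of them,
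whatever the number and the size of the factors.

\subsection{Finding a matrix of rank one over a finite field}

In this subsection the ground field is $F_q$. We identify $a\times b$ matrices with
elements of $V_1\otimes V_2$. Forms $\alpha\in V_1^*$ and $\beta\in V_2^*$ give
contractions $\alpha(w)\in V_2$ and $\beta(w)\in V_1$.

To decide whether $W\subset V_1\otimes V_2$ contains a matrix of rank one is the first
case of the MinRank problem, and it is NP-hard, see \cite{BFS}. Exhaustive search
takes about $q^{\min\{K,a,b\}}$ steps. The kernel attack of \cite{GC} guesses part of
the solution and solves a linear system for the rest. Its analysis assumes that this
system has the expected rank. We also guess and solve, but we prove a bound for all
inputs. For an approximate version of the problem, an algorithm that is
subexponential in the size of the matrices is given in \cite{BKS}.

Over a small field there may be no general element of the group, and the following
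lemma replaces Step 4 of the proof of Theorem \ref{det}. The trade-off between the
ranks of the two contractions is of the kind used in \cite{BCLSZ}. A square root
bound for products with vectors from both sides is obtained over the reals in
\cite{Am}.

\begin{lemma}\label{hook}
Let $U\subset V_1\otimes V_2$ have dimension at most $K$, and let $s\ge8\sqrt K$.
Choose $\alpha_1,\dots,\alpha_s\in V_1^*$ and $\beta_1,\dots,\beta_s\in V_2^*$
uniformly and independently. With probability at least $1/2$, no non-zero element of
$U$ is annihilated by all of them.
\end{lemma}
\begin{proof}
Let $\dim U=k>0$, and let $\rho$ be the maximal rank of a contraction
$\alpha:U\to V_2$, attained at $\gamma\in V_1^*$. Fix a $\rho\times\rho$ minor that is
non-zero for $\gamma$. For any $\alpha$, this minor of $\alpha+\lambda\gamma$ is a
polynomial of degree $\rho$ in $\lambda$. It vanishes at $\lambda$ to order at least
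$\rho-\rk(\alpha+\lambda\gamma)$. Averaging over $\lambda\in F_q$, we see that a
random $\alpha$ has expected rank at least $\rho(1-1/q)\ge\rho/2$ on $U$.

Each contraction with an element of $V_1^*$ imposes at most $\rho$ conditions on $U$.
So for some $h\ge k/\rho$ we can successively choose $u_1,\dots,u_h\in U$ and
$\gamma_1,\dots,\gamma_h\in V_1^*$ with $\gamma_i(u_i)\ne0$, and $\gamma_j(u_i)=0$ for
$j<i$. For a random $\beta$ we have $\gamma_i(\beta(u_i))\ne0$ with probability at
least $1/2$. The vectors $\beta(u_i)$ for which this happens are linearly independent,
by triangularity. So $\beta$ has expected rank at least $k/(2\rho)$ on $U$.

Let $k'$ be the dimension of the common kernel in $U$ of a random pair
$(\alpha,\beta)$. The expectation of $k-k'$ is at least
$\max\{\rho/2,k/(2\rho)\}\ge\sqrt k/2$. Hence that of $\sqrt k-\sqrt{k'}$ is at least
$1/4$. Now let $k_i$ be the dimension of the common kernel of the first $i$ pairs, and
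apply this to each of these kernels. We obtain
\[\sqrt K\ge\frac14\sum_{i=0}^{s-1}\Pr(k_i>0)\ge\frac s4\Pr(k_s>0).\qedhere\]
\end{proof}

\begin{thm}\label{algo}
There is a randomized algorithm that takes a basis of any $K$-dimensional space $W$ of
$a\times b$ matrices over $F_q$, and runs in time $q^{16\sqrt K+O(1)}(ab)^{O(1)}$. It
returns either nothing or a matrix of rank one in $W$. If $W$ contains such a matrix,
then it returns one with probability at least $2/3$.
\end{thm}
\begin{proof}
Put $s=\lceil8\sqrt K\rceil$. One round consists of the following steps, carried out
for each $k=1,\dots,K+1$. Let $W'$ be the common kernel of $k$ random linear forms on
$W$. Choose $\alpha_0,\dots,\alpha_s\in V_1^*$ and $\beta_0,\dots,\beta_s\in V_2^*$ at
random. For each pair $u,v\in F_q^{s+1}$ with $u_0=v_0=1$, compute the affine space
$\Lambda$ of all $(w,x,y)\in W'\times V_1\times V_2$ with
\[\alpha_i(x)=u_i,\quad\beta_i(y)=v_i,\quad\alpha_i(w)=u_iy,\quad\beta_i(w)=v_ix
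\qquad(0\le i\le s).\]
If $\Lambda$ is non-empty, and both $x$ and $y$ are injective functions on $\Lambda$,
solve the equation $w=x\otimes y$ on $\Lambda$. Any solution is a matrix of rank one
in $W$.

This equation can be solved by linear algebra. Let $\tau_1,\dots,\tau_n$ be affine
coordinates on $\Lambda$, and put $\tau_0=1$. By injectivity, and since
$\alpha_0(x)=\beta_0(y)=1$, there are linear forms $f_i$ and $g_i$ with
$\tau_i=f_i(x)=g_i(y)$ on $\Lambda$. The function $(f_i\otimes g_j)(w)$ is affine on
$\Lambda$, say equal to $\sum_hm_{ijh}\tau_h$. At a solution it equals $\tau_i\tau_j$.
So at a solution the vector $(\tau_0,\dots,\tau_n)$ is an eigenvector of each matrix
$M_i=(m_{ijh})_{j,h}$, with eigenvalue $\tau_i$. For each $e$ the non-zero spaces
$\bigcap_{i=1}^e\ker(M_i-\lambda_i)$ form a direct sum, by induction on $e$, so there
are at most $n+1$ of them. We list them for $e=1,\dots,n$ in turn, trying all $q$
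values of $\lambda_e$. This leaves at most $n+1$ points of $\Lambda$ to test.

Suppose that $\PP(W)$ has $Q\ge1$ rational points of rank one. We first isolate one of
them, as in \cite{VV}. Take the $k$ with $q^{k-1}<2Q\le q^k$. Each of the points lies
in $\PP(W')$ with probability $q^{-k}$, and these events are pairwise independent. So
exactly one of them, say $[x_0\otimes y_0]$, does so with probability at least
$Qq^{-k}(1-Qq^{-k})\ge1/(4q)$.

Given this, $\alpha_0(x_0)\beta_0(y_0)\ne0$ with probability at least $1/4$. We then
scale $x_0$ and $y_0$ such that both factors are $1$, and consider the pair
$u_i=\alpha_i(x_0)$, $v_i=\beta_i(y_0)$. For $i\ge1$ the forms $\alpha_i-u_i\alpha_0$
and $\beta_i-v_i\beta_0$ are independent uniform forms on $V_1/\langle x_0\rangle$ and
$V_2/\langle y_0\rangle$. Let $U$ be the image of $W'$ in the tensor product of these
two quotients. By Lemma \ref{hook}, with probability at least $1/2$ these forms have no
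common kernel in $U$.

Assume that all this happens. Then $(x_0\otimes y_0,x_0,y_0)\in\Lambda$. Let $(w,x,y)$
be a vector in the direction space of $\Lambda$, and put
\[z=w-x\otimes y_0-x_0\otimes y.\]
It is annihilated by all the $\alpha_i$ and $\beta_i$. Its image in the tensor product
of the quotients lies in $U$, and is therefore zero. As
$z\in\ker\alpha_0\otimes\ker\beta_0$, it follows that $z=0$. If $x=0$, then
$x_0\otimes y=w\in W'$. So $y$ is a multiple of $y_0$, and $\beta_0(y)=0$ gives $y=0$
and $w=0$. Thus $x$ is injective on $\Lambda$, and by symmetry so is $y$. The round
therefore finds $x_0\otimes y_0$.

A round succeeds with probability at least $1/(32q)$, so $64q$ rounds suffice. Each of
them takes time $q^{2s+O(1)}(ab)^{O(1)}$.
\end{proof}

\begin{rem}\label{eth}
For fixed $q$, the exponent cannot be replaced by $o(\sqrt K)$ unless the randomized
exponential time hypothesis fails. By \cite{IPZ}, this hypothesis excludes time
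$2^{o(n)}$ for 3-SAT, where $n$ is the number of variables plus the number of clauses.
Take one unknown for each variable and each clause, and one further unknown $x_0$.
Impose $x_i^2=x_0x_i$ for all $i$. A clause has the form $\ell_1\ell_2\ell_3=0$, where
each $\ell_j$ is some $x_i$ or $x_0-x_i$. With its own unknown $x_c$ we write it as
$\ell_1\ell_2=x_0x_c$ and $x_c\ell_3=0$. A non-zero solution has $x_0\ne0$, so the
formula is satisfiable if and only if there is a non-zero solution. The equations are
linear in the symmetric matrix $(x_ix_j)$. They define a space of symmetric matrices of
dimension $K\le(n+1)^2$, which contains a matrix of rank one precisely when the formula
is satisfiable.
\end{rem}

\section{Questions and Answers about the Maximal Degree}
\label{questions}

We close with the natural questions about $\delta_K$, and say how far the results above
answer them.

\begin{itemize}
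\item (Q1) Does the logarithm of the maximal degree have order $\sqrt K$?

\item Answer: Yes for $D_r$ with $r$ fixed, and for $G(l,m)$ with $l\ge2$ fixed, by
Corollaries \ref{detorder} and \ref{grassorder}. The same holds for Segre varieties
with a fixed number $n\ge2$ of factors, by Corollary \ref{tensors} and Example
\ref{detlower}. For all $G(l,m)$ together we only know that the order lies between
$\sqrt K$ and $\sqrt{K\log K}$.

\item (Q2) Does $K^{-1/2}\log\max_{a,b}\delta_K(D_1(a,b))$ tend to $\log4$, so that
general spaces of square matrices are asymptotically extremal?

\item Answer: We have not decided this. All limit points lie between $\log4$ and $2\pi$.

\item (Q3) Does Example \ref{detlower} give the right order of
$\log\max_{a,b}\delta_K(D_r(a,b))$, uniformly in $r$?

\item Answer: Yes for $r\le\sqrt K/\log(K+1)$, by Corollary \ref{detorder}. It also does
for $r\ge K^{1/2+\epsilon}$ with $\epsilon>0$ fixed, where both the example and the
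bound $(r+1)^{K-1}$ have a logarithm of order $K\log r$. The range in between is open.

\item (Q4) What is the worst case complexity, in terms of $K$, of finding a non-zero
matrix of rank at most $r$ over a fixed finite field?

\item Answer: For $r=1$ it is $2^{\Theta(\sqrt K)}$ up to a polynomial factor, under the
randomized exponential time hypothesis, by Theorem \ref{algo} and Remark \ref{eth}.
Theorem \ref{det} suggests the same for every fixed $r$, but we have no such algorithm
for $r\ge2$.
\end{itemize}

\end{document}
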